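\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=25mm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spec}{spec}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\s}{\mathfrak s}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\sG}{\mathsf G}
\newcommand{\sY}{\mathsf Y}
\newcommand{\cc}{\mathsf c}
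\newcommand{\ef}{\eta_{\mathfrak f}}
\newcommand{\av}[1]{\langle #1\rangle}
\allowdisplaybreaks

\title{Sharp local laws for arbitrarily deformed Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H=H_0+\lambda W$, where $W$ is a Wigner matrix and the Hermitian matrix $H_0$ and the coupling $\lambda>0$ are arbitrary. We prove a local law whose error, for every test matrix, is a constant multiple of the true fluctuation for GUE noise. It holds at all spectral parameters above the fluctuation scale, including real points in spectral gaps. We also show that, for every observable $A$, the Hilbert--Schmidt norm of $G(z_1)AG(z_2)$ equals its free counterpart up to a factor $1+o(1)$. We deduce eigenvalue rigidity, exact separation, and eigenstate thermalization at a rate that is attained in small spectral windows. No information on the shape of the density is used. This strengthens both main theorems of Cipolloni, Erd\H{o}s and Henheik on this model.
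\end{abstract}
\maketitle

\section{Introduction}

The $N\times N$ random matrix
\begin{equation}\label{H}
H=H_0+\lambda W
\end{equation}
describes a deterministic Hamiltonian $H_0$ exposed to mean-field noise of strength $\lambda$. For diagonal $H_0$ and Gaussian $W$ it is the model of Rosenzweig and Porter \cite{RP}. Its spectrum can contain bands with edges and cusps, isolated eigenvalues, and clusters of any intermediate size. The basic tool for studying it is a \emph{local law}, which compares $G(z)=(H-z)^{-1}$ with the solution $M(z)$ of the matrix Dyson equation.

The mean-field theory \cite{AEKS,EHRcusp} assumes $\|H_0\|\lesssim\lambda$ and $\|M\|\lesssim1/\lambda$, and it relies on the classification of the singularities of the density known as \emph{shape analysis} \cite{AEK}. Cipolloni, Erd\H{o}s and Henheik \cite{CEH} recently removed these assumptions. With $\eta=|\Im z|$, $\rho=\pi^{-1}|\av{\Im M}|$ and $\Gamma=\Im M/\av{\Im M}$, they proved
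\begin{equation}\label{old}
|\av{(G-M)B}|\prec\frac{\av{\Gamma BB^*}^{1/2}}{N\eta}\qquad\text{if}\quad N\eta\rho\ge N^\epsilon,\quad \|H_0\|+|z|\le\lambda N^C ,
\end{equation}
together with an isotropic version and a bound on eigenvector overlaps, the eigenstate thermalization hypothesis (ETH).

Three questions remain. First, for many $B$ the error in \eqref{old} exceeds the actual fluctuation by a power of $N$. Second, the condition $N\eta\rho\ge N^\epsilon$ keeps $z$ away from spectral gaps and isolated eigenvalues, and the absence of outliers is discussed in \cite[Section 3.3]{CEH} only under shape analysis. Third, the ETH rate of \cite{CEH} is not optimal. Erd\H{o}s, Henheik and Riabov \cite{EHR} found the optimal rate for mean-field models, even with correlated entries, by means of shape analysis. The corresponding improvement for general $H_0$ is left open in \cite[Remark 2.6(c)]{CEH}.

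We address all three questions with no condition on $H_0$ or $\lambda$. Theorem~\ref{thm:1G} bounds all moments of $\av{(G-M)B}$ in terms of its exact size for GUE noise, with no factor $N^\epsilon$ or $\log N$, on a domain that reaches the real axis in the gaps. Theorem~\ref{thm:rig} gives rigidity of every eigenvalue. Theorem~\ref{thm:2G} is a two resolvent law with a \emph{relative} error for \emph{every} observable, and it yields upper and lower bounds in ETH (Theorem~\ref{thm:ETH}). The gain over \cite{CEH} is a power of $N$ already in the bulk of the original Rosenzweig--Porter model, see Section~\ref{sec:example}.

For $H_0=0$, local laws adapted to the test matrix were obtained in \cite{CESrank}. Moment bounds without loss for $\av{G}$ go back to \cite{CMS} for Wigner matrices and to \cite{BMP} for $\beta$-ensembles, and finer information in the bulk is in \cite{HK,EK}. Exact separation originates in \cite{BS}; for \eqref{H} under further assumptions see \cite{CDFF,KY,AEKS,EHRcusp}. For Gaussian $W$ the eigenvalues of \eqref{H} form a Dyson Brownian motion, whose rigidity and support are studied in \cite{HL,AH,HX}, and in that case Theorem~\ref{thm:rig} overlaps with this literature. The comparison with a free model at finite $N$ follows the point of view of \cite{BBvH}.

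Our proof uses the cancellation along characteristics \cite{Pastur,vSW}, which also drives the zigzag strategy of \cite{EHRcusp,CEH}. We merge the two alternating flows of that strategy into the single interpolation $H_0+\sqrt t\,W$ and treat it by a cumulant expansion \cite{KKP}; for related interpolations see \cite{LS,BvH}. At $t=0$ we have $G=M$, so no global law is needed. The main observation is that the Gram matrix of $G(z_1)$, $G(z_2)$ and $G(z_1)AG(z_2)$ satisfies a closed system. An energy inequality (Lemma~\ref{lem:energy}) shows that this system is stable in the relative sense, and the case $A=\bm1$ supplies the bound on $\|G\|$ that is needed in the gaps. No earlier local law is used.

\subsection*{Notations}
We write $\av A=N^{-1}\Tr A$, $(A,B)=\av{A^*B}$ and $\|A\|_2=(A,A)^{1/2}$, while $\|A\|$ is the operator norm. Constants in $\lesssim$, $\sim$ and $O(\cdot)$ depend only on the $C_p$ below and on parameters declared fixed, and $N$ is always large. An event has \emph{very high probability} if its complement has probability $O(N^{-C})$ for each fixed $C$. We write $X\prec Y$ if, for each fixed $\xi>0$, $|X|\le N^\xi Y$ with very high probability. All statements are uniform in $H_0$, $\lambda$ and in the deterministic spectral parameters, matrices, vectors and indices that they contain.

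\section{Main results}

Throughout, $H_0=H_0^*\in\C^{N\times N}$ and $\lambda>0$ are deterministic and otherwise arbitrary.

\begin{assumption}\label{ass}
The entries $W_{ab}$, $a\le b$, of $W=W^*$ are independent and centred, real or complex. They satisfy $\E|W_{ab}|^2=1/N$ for $a<b$, and $\E|\sqrt NW_{ab}|^p\le C_p$ for all $a\le b$ and all $p$.
\end{assumption}

For $z\notin\R$ let $M=M(z)$ be the unique solution of
\begin{equation}\label{MDE}
M=\big(H_0-z-\lambda^2\av M\big)^{-1},\qquad \Im z\,\Im M>0 .
\end{equation}
Let $s$ be a standard semicircular element, free from $\C^{N\times N}$, in a von Neumann algebra with a faithful trace extending $\av\cdot$. We keep the symbols $\av\cdot$, $(\cdot,\cdot)$ and $\|\cdot\|_2$ in this algebra. Put
\[
h:=H_0+\lambda s,\qquad g(z):=(h-z)^{-1},
\]
and let $\mu$ be the distribution of $h$, the self-consistent density of states. The function $M$ extends continuously to $\C\setminus\supp\mu$, and \emph{spectral parameters are always taken from this set}. Define
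\begin{equation}\label{ell}
\beta:=1-\lambda^2\|M\|_2^2,\qquad
\ell_0:=\frac{N\eta^2}{\lambda^2\beta}=\pi N\eta\rho+\frac{N\eta^2}{\lambda^2},\qquad
\ell:=\ell_0+\frac{\sqrt N}{\lambda^2\beta\,\|g^2\|_2},
\end{equation}
where $\|g^2\|_2^2=\int|x-z|^{-4}\mu(\dd x)$. The quantity $\ell(z)$ replaces $N\eta\rho$. For two spectral parameters, with $M_i=M(z_i)$, set
\begin{align}
D=D(z_1,z_2;A)&:=M_1AM_2+\frac{\lambda^2\av{M_1AM_2}}{1-\lambda^2\av{M_1M_2}}M_1M_2,\label{D}\\
\s(z_1,z_2;A)&:=\lambda^2\sqrt{\beta(z_1)\beta(z_2)}\;\|g(z_1)Ag(z_2)\|_2 .\notag
\end{align}
Finally, with $D=D(z,z;B)$, set
\begin{equation}\label{sigma}
\sigma(z,B)^2:=\frac{\lambda^2}{N^2}\bigg(\frac{\|D\|_2^2}{\beta}+\frac{\lambda^2|(M,D)|^2}{\beta^2}\bigg).
\end{equation}
The following lemma, proved in Appendix~\ref{app}, expresses the free quantities through $M$.

\begin{lemma}\label{lem:formula}
We have $\beta=(1+\lambda^2\|g\|_2^2)^{-1}\in(0,1)$ and
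\begin{equation}\label{sformula}
\s(z_1,z_2;A)^2=\lambda^4\|D\|_2^2+2\lambda^6\Re\frac{(M_1,D)(D,M_2)}{1-\lambda^2(M_1,M_2)} .
\end{equation}
In particular,
\begin{equation}\label{sigmacomp}
\sigma(z,B)^2\le N^{-2}\lambda^2\beta\,\|gBg\|_2^2\le2\sigma(z,B)^2 .
\end{equation}
\end{lemma}

\subsection{Single resolvent local law}
Let $\Xi_z$ be the event that $\operatorname{dist}(z,\spec H)\ge\lambda/N$. It is the whole probability space if $\eta\ge\lambda/N$.

\begin{theorem}[Sharp local law]\label{thm:1G}
Fix $\epsilon>0$ and $p\in\mathbb N$, and let $\ell(z)\ge N^\epsilon$. Then $\Xi_z$ has very high probability, and for every $B\in\C^{N\times N}$
\begin{equation}\label{1G}
\E\Big[\big|\av{(G(z)-M(z))B}\big|^{2p}\,;\,\Xi_z\Big]\lesssim\sigma(z,B)^{2p}.
\end{equation}
If $W$ is a GUE matrix and $p=1$, the left side equals $(1+O(N^{-\epsilon/4}))\,\sigma(z,B)^2$. Moreover, for all $\bm x,\bm y\in\C^N$,
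\begin{equation}\label{iso}
|\av{\bm x,(G-M)\bm y}|\prec\frac{\lambda}{\sqrt{N\beta}}\,\|M\bm x\|\,\|M\bm y\| .
\end{equation}
\end{theorem}

For $E\in\R$ define the \emph{fluctuation scale} $\ef(E)$ by $\ell_0(E+\ii\ef(E))=1$; see Lemma~\ref{lem:M}(i). It is at most $\lambda/\sqrt N$, and at most the scale defined by $N\eta\rho=1$ in \cite{CEH}.

\begin{remark}
(a) [Comparison] Theorem~\ref{thm:1G} contains \cite[Theorem 2.3]{CEH}. Indeed, $\ell\ge N\eta\rho$. Also $\|gBg\|_2^2\le\eta^{-2}\|g\|_2^2\av{\Gamma BB^*}$, so by \eqref{sigmacomp} $\sigma$ is at most the right side of \eqref{old}. Since $\lambda^2|M|^2=(1-\beta)\Gamma$, the right side of \eqref{iso} is at most $(\pi\rho\,\Gamma_{\bm x\bm x}\Gamma_{\bm y\bm y}/N\eta)^{1/2}$.

(b) [Domain] Let $x_0$ be a point of $\supp\mu$ nearest to $z$, and suppose $d=|z-x_0|\ge\ef(x_0)$. From $\lambda^2\|g^2\|_2^2\le1/(\beta d^2)$ and $\beta(z)\le2\beta(x_0+\ii d)$ we get $2\ell(z)^2\ge\ell_0(x_0+\ii d)\ge d/\ef(x_0)$. So the theorem applies to every $z$, real or not, with $d\ge N^{3\epsilon}\ef(x_0)$.
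\end{remark}

\subsection{Rigidity and exact separation}
Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues of $H$, with orthonormal eigenvectors $\bm u_i$. Put $\mathcal N(E)=\#\{i:\lambda_i\le E\}$ and $\mathcal N_\mu(E)=N\mu((-\infty,E])$. The measure $\mu$ has no atoms because $|\av M|\le1/\lambda$. Let $\gamma_i$ be the smallest solution of $\mathcal N_\mu(\gamma_i)=i-\frac12$.

\begin{theorem}[Rigidity]\label{thm:rig}
\textup{(a)} Fix $\epsilon>0$. If $E\in\R\setminus\supp\mu$ and $\ell(E)\ge N^\epsilon$, then $\mathcal N(E)=\mathcal N_\mu(E)$ with very high probability.

\textup{(b)} For all $E\in\R$ and $1\le i\le N$,
\[
|\mathcal N(E)-\mathcal N_\mu(E)|\prec1,\qquad|\lambda_i-\gamma_i|\prec\ef(\gamma_i).
\]
\end{theorem}

\subsection{Two resolvent law and eigenstate thermalization}

\begin{theorem}[Multiplicative two resolvent law]\label{thm:2G}
Fix $\epsilon>0$ and let $\ell:=\ell(z_1)\wedge\ell(z_2)\ge N^\epsilon$. For every $A\in\C^{N\times N}$,
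\begin{equation}\label{2G}
\Big|\|G(z_1)AG(z_2)\|_2^2-\|g(z_1)Ag(z_2)\|_2^2\Big|\prec\ell^{-1/2}\,\|g(z_1)Ag(z_2)\|_2^2 .
\end{equation}
\end{theorem}

For $\Im z_i>0$ we have $\eta_1\eta_2\|G(z_1)AG(z_2)\|_2^2=\av{\Im G(z_1)A\Im G(z_2)A^*}$. Thus \eqref{2G} gives, for all $A$, the asymptotics of the quantity that \cite[Theorem 4.2]{CEH} bounds from above for regular $A$.

\begin{theorem}[Eigenstate thermalization]\label{thm:ETH}
\textup{(a)} Let $\widehat\gamma_i=\gamma_i+\ii\ef(\gamma_i)$. For all $i,j$, $A\in\C^{N\times N}$, $c\in\C$ and $\bm x\in\C^N$,
\begin{equation}\label{ETH}
|\av{\bm u_i,A\bm u_j}-c\,\delta_{ij}|\prec\frac{\s(\widehat\gamma_i,\widehat\gamma_j;A-c)}{\sqrt N},\qquad
|\av{\bm u_i,\bm x}|\prec\frac{\lambda\|M(\widehat\gamma_i)\bm x\|}{\sqrt N}.
\end{equation}

\textup{(b)} Fix $\epsilon,c_0>0$. There is $K=K(c_0)$ with the following property. Let $z=E+\ii\eta$ satisfy $\ell_0(z)\ge N^\epsilon$ and $\eta\,\partial_\eta\beta(z)\ge c_0\beta(z)$, and let $I=\{k:|\lambda_k-E|\le K\eta\}$. Then for every $A$, with very high probability, $1\le|I|\lesssim\ell_0(z)$ and
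\begin{equation}\label{ETHlow}
\frac1{|I|^2}\sum_{k,l\in I}|\av{\bm u_k,A\bm u_l}|^2\gtrsim\frac{\s(z,z;A)^2}{N}.
\end{equation}
\end{theorem}

\begin{remark}\label{rem:ETH}
(a) [Centring] For $i=j$ the best constant in \eqref{ETH} is the microcanonical average $c=\av{|g|^4A}/\av{|g|^4}$, with $g=g(\widehat\gamma_i)$. The idea of choosing the centring by such a minimization is from \cite{EHR}. Another useful choice is
\[
c=a+\lambda^2\av{M(A-a)M},\qquad a=\frac{\av{|M|^2MA}}{\av{|M|^2M}},\qquad M=M(\widehat\gamma_i).
\]
For $A-c$ it gives $D=M(A-a)M$ and $(M,D)=0$, hence
\begin{equation}\label{explicit}
|\av{\bm u_i,A\bm u_i}-c|\prec N^{-1/2}\lambda^2\|M(A-a)M\|_2 .
\end{equation}
If $\lambda=1$ and $\|M\|\lesssim1$, the right side is $O(N^{-1/2}\|A\|_2/|\av{|M|^2M}|)$. This recovers, for deformed Wigner matrices, the rates $N^{-1/2}$ at regular edges and $N^{-1/4}$ at cusps found in \cite{EHR}.

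(b) [Sharpness] We have $\eta\partial_\eta\beta/\beta=2\lambda^2\beta\eta^2\|g^2\|_2^2$. The hypothesis of Theorem~\ref{thm:ETH}(b) therefore says that a fixed fraction of $1+\lambda^2\int|x-z|^{-2}\mu(\dd x)$ comes from $|x-E|\lesssim\eta$, as it does in the bulk, at edges and at cusps. For $z=\gamma_i+\ii N^\epsilon\ef(\gamma_i)$ we have $\ell_0(z)\le N^{2\epsilon}$ and $\s(z,z;\cdot)\ge N^{-2\epsilon}\s(\widehat\gamma_i,\widehat\gamma_i;\cdot)$. So under this hypothesis, for every $A$ and $c$, the bound \eqref{ETH} with $i=j$ is attained up to $O(N^{2\epsilon})$ by some pair among $O(N^{2\epsilon})$ consecutive eigenvectors around $\bm u_i$.

(c) [Limitations] We prove no lower bound for a prescribed pair $(i,j)$ or at isolated eigenvalues. The lower bound in Theorem~\ref{thm:1G} is proved only for GUE noise, and we do not treat the range $\ell=N^{o(1)}$.
\end{remark}

\section{Consequences of the local laws}

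From now on we set $\lambda=1$, except in Section~\ref{sec:example}. The general case follows by dividing $H$ and $z$ by $\lambda$. Write
\[
\omega=z+\av M,\qquad\nu=|\Im\omega|,\qquad b=1-\av{M^2},\qquad Q=\|M^2\|_2^2+2|(M,M^2)|^2/\beta .
\]
Then $M=(H_0-\omega)^{-1}$. The imaginary part of \eqref{MDE}, and \eqref{sformula} with $A=\bm1$, give
\begin{equation}\label{basic}
\eta=\beta\nu,\qquad\ell_0=N\beta\nu^2,\qquad Q=|b|^2\beta^2\|g^2\|_2^2 .
\end{equation}
The next three deterministic lemmas are proved in Appendix~\ref{app}. The second one takes the place of shape analysis.

\begin{lemma}[$M$-bounds]\label{lem:M}
\textup{(i)} For fixed $E$, $\ell_0(E+\ii\eta)/\eta$ increases and $\ell_0(E+\ii\eta)/\eta^2$ decreases in $\eta>0$. Also $N\eta^2\le\ell_0\le N\eta(\eta+1)$.

\textup{(ii)} $\|M\|^2\le N\beta/\ell_0$ and $\beta^2\|g^2\|_2^2\le N/\ell_0$.

\textup{(iii)} If $\ell\ge16$ and $\ell_0\le\ell/2$, then $|b|\le2\beta$, $\beta\|g^2\|_2\le2\sqrt N/\ell$ and $\|M\|^2\le4N\beta/\ell$.

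\textup{(iv)} If $\ell_0\ge1$ or $\ell\ge16$, then $\s(z,z;\bm y\bm x^*)\lesssim N^{-1/2}\|M\bm x\|\|M\bm y\|$.
\end{lemma}

\begin{lemma}[Detecting a gap]\label{lem:gap}
There is a universal $\alpha_0\in(0,1)$ such that the following holds. If $\ell_0(z)\ge16$ and $N\eta^4\|g(z)^2\|_2^2\le\alpha_0$, then there is a real $z'\notin\supp\mu$ with $|z'-\Re z|\le\eta$ and $\ell(z')\ge\ell_0(z)$.
\end{lemma}

\begin{lemma}\label{lem:low}
For all $z$ and $A$ we have $\|g^2Ag^2\|_2^2\ge\frac18\beta^2\|g^2\|_2^4\,\|gAg\|_2^2$.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:rig}(b)}
Part (a) is proved in Section~\ref{sec:concl}. Fix a small $\epsilon>0$ and let $\eta_0=N^\epsilon\ef(E)$. By Lemma~\ref{lem:M}(i), $\eta_0\ge1/N$ and $N^\epsilon\le\ell_0(E+\ii\eta_0)\le N^{2\epsilon}$. As in Pleijel's inversion formula, for real $y$,
\[
\pi\Big(\frac12-\bm1(y\le0)\Big)=\int_{\eta_0}^\infty\frac{y\,\dd\eta}{y^2+\eta^2}+\frac{\eta_0y}{y^2+\eta_0^2}+O\Big(\frac{\eta_0^2}{y^2+\eta_0^2}\Big).
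\]
Put $y=x-E$ and integrate against $\sum_i\delta_{\lambda_i}-N\mu$. With $f(\eta)=N|\av{(G-M)(E+\ii\eta)}|$ we obtain
\[
|\mathcal N(E)-\mathcal N_\mu(E)|\lesssim\int_{\eta_0}^\infty f(\eta)\,\dd\eta+\eta_0f(\eta_0)+\ell_0(E+\ii\eta_0).
\]
By \eqref{1G} and \eqref{sigmacomp}, each $L^p$ norm of $f(\eta)$ is $O(\sqrt\beta\|g^2\|_2)=O(\eta^{-1}\wedge\eta^{-2})$. By Minkowski's inequality, each $L^p$ norm of the right side is $O(N^{2\epsilon})$. This proves the first bound.

For the second, let $\Delta=N^{10\epsilon}\ef(\gamma_i)$ and $J=[\gamma_i,\gamma_i+\Delta]$. We show that $\mathcal N(\gamma_i+\Delta)\ge i$ with very high probability; the bound $\mathcal N(\gamma_i-\Delta)<i$ is symmetric. If $N\mu(J)\ge N^\epsilon$, this follows from the first bound.

Otherwise, cut $J$ into $\lceil N^{2\epsilon}\rceil$ equal intervals. One of them, $J'$ with midpoint $E'$, has $N\mu(J')\le N^{-\epsilon}$. Since $\ell_0=N\eta^2(1+\|g\|_2^2)$ and $|E'-\gamma_i|\le\Delta$,
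\[
\ell_0(E'+\ii\Delta)\sim\ell_0(\gamma_i+\ii\Delta)\ge N^{10\epsilon}.
\]
Choose $z=E'+\ii\eta$ with $\ell_0(z)=N^\epsilon$. By Lemma~\ref{lem:M}(i), $\eta\lesssim N^{-9\epsilon}\Delta\lesssim N^{-7\epsilon}|J'|$. Splitting the integral into $J'$ and its complement gives
\[
N\eta^4\int\frac{\mu(\dd x)}{|x-z|^4}\le N\mu(J')+\frac{4\eta^2}{|J'|^2}\,\ell_0(z)\le2N^{-\epsilon}.
\]
Lemma~\ref{lem:gap} yields $z'\in J'\setminus\supp\mu$ with $\ell(z')\ge N^\epsilon$. By part (a), $\mathcal N(z')=\mathcal N_\mu(z')\ge i-\frac12$ with very high probability, and $\mathcal N(z')$ is an integer. \qed

\subsection{Proof of Theorem~\ref{thm:ETH}}
As in \cite{CESeth}, we start from
\begin{equation}\label{spectral}
N\|G(z_1)AG(z_2)\|_2^2=\sum_{k,l}\frac{|\av{\bm u_k,A\bm u_l}|^2}{|\lambda_k-z_1|^2|\lambda_l-z_2|^2}.
\end{equation}

(a) Replacing $A$ by $A-c$, we may take $c=0$. Let $z_1=\gamma_i+\ii N^\epsilon\ef(\gamma_i)$ and $z_2=\gamma_j+\ii N^\epsilon\ef(\gamma_j)$. Keep only the term $(i,j)$ in \eqref{spectral}, and apply rigidity and \eqref{2G}. Increasing the imaginary parts decreases $\|g(z_1)Ag(z_2)\|_2$, so with very high probability
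\[
|\av{\bm u_i,A\bm u_j}|^2\lesssim N^{1+4\epsilon}\ef(\gamma_i)^2\ef(\gamma_j)^2\|g(\widehat\gamma_i)Ag(\widehat\gamma_j)\|_2^2 .
\]
As $N\ef(\gamma_i)^2=\beta(\widehat\gamma_i)$, this is the first bound. The second follows by taking $A=\bm x\bm x^*$ and using Lemma~\ref{lem:M}(iv).

(b) Normalize $\|gAg\|_2=1$ and let $f(x)=|x-z|^{-2}-|x-z-\ii\eta|^{-2}$. Then
\[
\tfrac34\eta^2|x-z|^{-4}\le f(x)\le3\eta^2|x-z|^{-4},\qquad f(x)\le|x-z|^{-2}\le\eta^{-2}.
\]
The hypothesis reads $2\beta\eta^2\|g^2\|_2^2\ge c_0$. Hence Lemma~\ref{lem:low} gives $\av{f(h)Af(h)A^*}\ge2c_1$ with $c_1=c_1(c_0)>0$. Apply \eqref{2G} to the four pairs in $\{z,z+\ii\eta\}^2$. With very high probability, $\av{f(H)Af(H)A^*}\ge c_1$ and $\|GAG\|_2^2\le2$. In the spectral decomposition of $\av{f(H)Af(H)A^*}$, the pairs $(k,l)\notin I^2$ contribute at most $6K^{-2}\|GAG\|_2^2$. For $K^2=24/c_1$ we get
\[
\sum_{k,l\in I}|\av{\bm u_k,A\bm u_l}|^2\ge\tfrac12c_1N\eta^4 ,
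\]
and in particular $I\ne\emptyset$. Finally $|I|\le(K^2+1)N\eta\Im\av G\lesssim\ell_0=N\eta^2/\beta$ with very high probability, by \eqref{1G}. Since $\s(z,z;A)=\beta$, this proves \eqref{ETHlow}. \qed

\subsection{The Rosenzweig--Porter model}\label{sec:example}
Let $H_0=\operatorname{diag}(k/N)_{k\le N}$ and $N^{-1/2+\epsilon}\le\lambda\le N^{-\epsilon}$. Take $i=\lfloor N/4\rfloor$, and let $A$ project onto the sites $k>N/2$, so that $\av{\bm u_i,A\bm u_i}$ is the weight of a distant tail of $\bm u_i$. Here $M=(H_0-\omega)^{-1}$ with $\Re\omega=\frac14+o(1)$ and $\nu=\Im\omega\sim\lambda^2$. Comparing sums with integrals gives
\[
\|MAM\|_2\sim1,\qquad\|M^2\|_2^2\sim\nu^{-3},\qquad|\av{|M|^2M}|\ge\nu\|M^2\|_2^2\sim\nu^{-2}.
\]
Hence $|a|\lesssim\nu^2$ in Remark~\ref{rem:ETH}(a), and the error in \eqref{explicit} is $O(\lambda^2/\sqrt N)$. The control parameter of \cite[Theorem 2.5]{CEH} is at least $\av{\Gamma A}\av{\Gamma^2(1-A)}^{1/2}\sim\lambda$, so the error there is at least of order $\lambda/\sqrt N$.

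\section{Local law proofs: a single interpolation}

\subsection{Characteristics and the free flow}
Let $\omega_1,\omega_2\in\C\setminus\spec H_0$ be such that $M_i=(H_0-\omega_i)^{-1}$ satisfies $q_i:=\|M_i\|_2^2<1$. Let $A_0\in\C^{N\times N}$ and $D=M_1A_0M_2$. For $t\in[0,1]$ put
\begin{gather*}
z_i(t)=\omega_i-t\av{M_i},\qquad A(t)=A_0-t\av D,\qquad\beta_i=\beta_i(t)=1-tq_i,\\
H_t=H_0+\sqrt t\,W,\qquad h_t=H_0+\sqrt t\,s,\qquad g_i=(h_t-z_i(t))^{-1},\qquad x=g_1A(t)g_2 .
\end{gather*}

\begin{lemma}[Free flow]\label{lem:free}
The operators $h_t-z_i(t)$ are invertible, and $M_i$ is the conditional expectation of $g_i$ onto $\C^{N\times N}$. With $\zeta_{ij}=(M_i,M_j)$ and $i'=3-i$,
\begin{equation}\label{freegram}
\begin{gathered}
(g_i,g_j)=\frac{\zeta_{ij}}{1-t\zeta_{ij}},\qquad(g_i,x)=\frac{(M_i,D)}{\beta_i(1-t\zeta_{ii'})},\\
\beta_1\beta_2\|x\|_2^2=\|D\|_2^2+2t\Re\frac{(M_1,D)(D,M_2)}{1-t\zeta_{12}} .
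\end{gathered}
\end{equation}
\end{lemma}

The proof is in Appendix~\ref{app}. Differentiating \eqref{freegram} gives the closed system
\begin{equation}\label{ODE}
\begin{gathered}
\partial_t(g_i,g_j)=(g_i,g_j)^2,\qquad\partial_t(g_i,x)=\big[(g_i,g_i)+(g_i,g_{i'})\big](g_i,x),\\
\partial_t(x,x)=\big[(g_1,g_1)+(g_2,g_2)\big](x,x)+2\Re\big[(g_1,x)(x,g_2)\big].
\end{gathered}
\end{equation}

Now let a \emph{triple} $(z_1,z_2,A)$ be given, with $\ell=\ell(z_1)\wedge\ell(z_2)\ge N^\epsilon$. We choose
\[
\omega_i=z_i+\av{M(z_i)},\qquad A_0=A+\frac{\av{M_1AM_2}}{1-\av{M_1M_2}} .
\]
Then $z_i(1)=z_i$, $A(1)=A$, $\beta_i(1)=\beta(z_i)$, and $D$ is the matrix \eqref{D}. We always normalize $A$ so that $\|x(1)\|_2=1$. Let $q_0=\sqrt{q_1q_2}$ and $q_*=q_1\vee q_2$. For $i\in\{0,1,2,*\}$ define the functions of time
\[
\beta_i=1-tq_i,\qquad\vartheta_i=\frac{\beta_i(1)}{\beta_i}\le1,\qquad\kappa_i=\frac{q_i}{\beta_i}=\partial_t\log\vartheta_i,
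\]
and put $r=1/\beta_*$ and $n_X=\sqrt{\vartheta_*\log N}$. We have $\frac12(\beta_1+\beta_2)\le\beta_0\le\beta_1\vee\beta_2$, and $(1-q)/(1-tq)$ decreases in $q$. Therefore
\begin{equation}\label{elem}
\vartheta_1,\vartheta_2\lesssim\vartheta_0,\qquad\vartheta_0\vartheta_*\sim\vartheta_1\vartheta_2,\qquad 2\kappa_0\le\kappa_1+\kappa_2\le\kappa_0+\kappa_* .
\end{equation}
By \eqref{freegram}, $\|g_i\|_2^2=\kappa_i$ and $|(g_1,g_2)|\le\kappa_0$. Lemma~\ref{lem:M}(ii),(iii) give
\begin{equation}\label{Mnorm}
q_i\le\|M_i\|^2\lesssim N\beta_i(1)/\ell,\qquad\text{hence}\qquad r\lesssim N,\qquad\int_0^1r\,\dd t\lesssim\log N .
\end{equation}

In general $\beta_1\beta_2\|x\|_2^2$ is not increasing in $t$, so errors made at early times could be large compared with its final value. The next lemma shows that only the direction $g_1-g_2$ is responsible for this.

\begin{lemma}[Energy inequality]\label{lem:energy}
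There is a deterministic function $c=c(t)\in\C$ such that
\[
\|x+c(g_1-g_2)\|_2^2\le\vartheta_1\vartheta_2,\qquad|c|^2\lesssim\beta_*n_X^2 .
\]
In particular $\|x\|_2\lesssim n_X$.
\end{lemma}

\begin{proof}
Let $y=x+c(g_1-g_2)$ and $p_i=(g_i,y)$. For constant $c$, $y$ is the element $x$ that belongs to $A_0+c(\omega_1-\omega_2)$, so \eqref{ODE} gives $\partial_t(\beta_1\beta_2\|y\|_2^2)=2\beta_1\beta_2\Re p_1\bar p_2$. Now let $c$ solve the linear equation $\dot c=\frac12(p_1-p_2)$ with $c(1)=0$. Then
\[
\partial_t\big(\beta_1\beta_2\|y\|_2^2\big)=\beta_1\beta_2\big(2\Re p_1\bar p_2+|p_1-p_2|^2\big)=\beta_1\beta_2\big(|p_1|^2+|p_2|^2\big)\ge2\beta_1\beta_2|\dot c|^2 .
\]
Integration gives the first claim, and also $2\int_0^1\beta_1\beta_2|\dot c|^2\,\dd t\le\beta_1(1)\beta_2(1)$. By Cauchy--Schwarz and \eqref{Mnorm},
\[
|c|^2\le\beta_1(1)\beta_2(1)\int_0^1\frac{\dd t}{\beta_1\beta_2}\lesssim\beta_*(1)\log N=\beta_*n_X^2 .\qedhere
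\]
\end{proof}

\subsection{A stability lemma}
Fix $0<\xi\le\epsilon/100$ and put $\psi=N^\xi$. We consider functions $f(t,H)$ of time and of a Hermitian matrix. Let $\partial_{ab}$ be the complex linear extension of the derivative in $H$, taken in the direction $E^{ab}=\bm e_a\bm e_b^*$. Set
\[
\cL=\partial_t+\frac1{2N}\sum_{a,b}\partial_{ab}\partial_{ba},\qquad d^{ab}_k(f)=N^{-k/2}\max_{0\le j\le k}\big|\partial_{ab}^j\partial_{ba}^{k-j}f\big| .
\]
Let $\Phi$ be smooth, with bounded $\partial_t\Phi$ and bounded derivatives in $H$. Apply the cumulant expansion \cite{KKP,HK}, up to a fixed order $K$, to $\frac1{2\sqrt t}\sum_{a,b}\E W_{ab}\partial_{ab}\Phi$. Evaluating everything at $(t,H_t)$, we get
\begin{equation}\label{cum}
\begin{gathered}
\Big|\frac{\dd}{\dd t}\E\Phi-\E\cL\Phi\Big|\lesssim\E\,\mathcal E\Phi+N^2\sup_{H,a,b}d^{ab}_{K+1}(\Phi),\\
\mathcal E\Phi:=\sum_{a,b}\Big(\frac{|\partial_{ab}^2\Phi|}N+\sum_{k=3}^Kd^{ab}_k(\Phi)\Big).
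\end{gathered}
\end{equation}
The first term of $\mathcal E\Phi$ accounts for $\E W_{ab}^2$ and for the diagonal variances. For GUE the left side of \eqref{cum} vanishes.

We say that $f$ has \emph{weight} $w=w(t)$ on a set if there, for each fixed $k\ge1$ and $K$,
\begin{equation}\label{weight}
\max_{a,b}d_k^{ab}(f)\lesssim w\,\psi^{-(k-4)_+},\qquad\sum_{a,b}d_k^{ab}(f)^2\lesssim rw^2,\qquad\mathcal Ef\lesssim rw .
\end{equation}
Suppose $Z$ has weight $w$, and let $F=|Z|^{2p}$ and $P=\sum_{n=1}^{2p}w^n|Z|^{2p-n}$. Use the Leibniz rule, and apply Cauchy--Schwarz in $(a,b)$ to each term with at least two differentiated factors. This gives
\begin{equation}\label{leib}
\begin{gathered}
\mathcal EF+\big|\cL F-2p|Z|^{2p-2}\Re(\bar Z\cL Z)\big|\lesssim rP,\qquad\sum_{a,b}d_k^{ab}(F)^2\lesssim rP^2,\\
\max_{a,b}d_k^{ab}(F)\lesssim\sum_{n=1}^{2p}w^n\psi^{-(k-4n)_+}|Z|^{2p-n}.
\end{gathered}
\end{equation}

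\begin{lemma}\label{lem:stab}
Let $(Z_\alpha)$ be a family of at most $N^3$ functions with $Z_\alpha(0,H_0)=0$. Assume that they are smooth on a relatively open set of pairs $(t,H)$, at whose boundary $\max_\alpha|Z_\alpha|\to\infty$. Assume that on $\cU=\{\max_\alpha|Z_\alpha|\le1\}$ each $Z_\alpha$ has weight $\psi^{-1}$ and satisfies
\begin{equation}\label{drift}
\cL Z_\alpha=\mathsf a_\alpha Z_\alpha+O(r/\psi),\qquad\Re\mathsf a_\alpha\le0,\quad|\mathsf a_\alpha|\lesssim r .
\end{equation}
Fix an integer $p\ge3/\xi$ and let $S=\sum_\alpha|Z_\alpha|^{2p}$, with $S=\infty$ outside the open set. Then
\[
\sup_{0\le t\le1}\mathbb P\big(S(t,H_t)\ge\tfrac12\big)\lesssim N^3\psi^{-p}.
\]
In particular, for each $t$, $(t,H_t)\in\cU$ with very high probability.
\end{lemma}

\begin{proof}
Let $\chi$ be smooth and nondecreasing, with $\chi(y)=y$ for $y\le\frac12$ and $\chi$ constant on $[1,\infty]$. Then $\Phi=\chi(S)$ is smooth everywhere, and its derivatives vanish outside $\{S\le1\}\subset\cU$. On $\{S\le1\}$ put $\widetilde S=S+N^3\psi^{-p}\le2$. We have
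\[
\psi^{-n/2}|Z|^{2p-n}\le|Z|^{2p}+\psi^{-p},\qquad\tfrac n2+(k-4n)_+\ge\tfrac k8 .
\]
Summing \eqref{leib} over $\alpha$ and using \eqref{drift} therefore gives
\[
(\cL S)_++\mathcal ES\lesssim r\psi^{-1/2}\widetilde S,\qquad\sum_{a,b}d_k^{ab}(S)^2\lesssim r\psi^{-1}\widetilde S^2,\qquad d^{ab}_k(S)\lesssim\psi^{-k/8},\qquad|\cL S|\lesssim r .
\]
By the chain rule and $\chi'\ge0$, we have everywhere
\[
(\cL\Phi)_++\mathcal E\Phi\lesssim r\psi^{-1/2}(\Phi+N^3\psi^{-p}),\qquad d^{ab}_k(\Phi)\lesssim\psi^{-k/8},
\]
and $\partial_t\Phi$ is bounded. Choose $K$ so large that the last term in \eqref{cum} is $O(\psi^{-p})$. Since $\Phi(0,H_0)=0$ and $\psi^{-1/2}\int_0^1r\,\dd t=o(1)$, Gronwall's lemma gives $\E\Phi\lesssim N^3\psi^{-p}$. Markov's inequality finishes the proof.
\end{proof}

\subsection{The closed family}
As functions of $(t,H)$, let
\[
G_i=(H-z_i(t))^{-1},\qquad X=G_1A(t)G_2 .
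\]
Put $n_{G_i}=\beta_i^{-1/2}$, and $m_a=\|M_i\bm e_a\|$ with $i$ clear from the context. For $Y,Y'\in\{G_1,G_2,X\}$ let $y,y'\in\{g_1,g_2,x\}$ be their free counterparts. To the triple we attach the functions $Z=\Delta/(\psi^jw)$ listed below, for all $i\in\{1,2\}$ and all $a,b$.
\[
\renewcommand{\arraystretch}{1.45}
\begin{array}{c|l|l|c}
\text{row}&\Delta&w&j\\\hline
1&\delta_i:=\av{G_i-M_i}&\sqrt{\vartheta_i/(N\ell\beta_i)}&1\\
2&(G_i-M_i)_{ab}&m_am_b/\sqrt{N\beta_i}&1\\
3&\|G_i\bm e_a\|^2-m_a^2/\beta_i&m_a^2/(\beta_i\sqrt\ell)&2\\
4&\delta_X:=\av{X-D}&n_X\sqrt{\vartheta_0/(N\ell)}&2\\
5&(Y,Y')-(y,y')\ \text{ for }(G_1,G_2),\ (G_i,X),\ (X,X)&\vartheta_0n_Yn_{Y'}/\sqrt\ell&1,\,2,\,3\\
6&(X-D)_{ab},\ \text{ only if }z_1=z_2&\vartheta_1\sqrt{N\beta_1/\ell}&1
\end{array}
\]
Our family consists of these functions for the given triple and for the two auxiliary triples $(z_i,z_i,\bm1/\|g(z_i)^2\|_2)$, all with the same $\ell$. They vanish at $(0,H_0)$ and are smooth where $G_1,G_2$ exist. Row 5 of the auxiliary triples contains $\|G_i\|_2^2$, which diverges at the boundary of that set.

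\begin{proposition}\label{prop:main}
This family satisfies the hypotheses of Lemma~\ref{lem:stab}. If $z_1=z_2$, then on $\cU$ the function
\[
Z_A:=\av{(G_1-M_1)A(t)}/\sigma(z_1,A)
\]
has weight $\sqrt{\vartheta_1}$ and satisfies $|\cL Z_A|\lesssim\psi^4\ell^{-1}\vartheta_1r$.
\end{proposition}

This statement is deterministic and is proved in Section~\ref{sec:prop}. There we also show that $\|G_i\|\le N$ on $\cU$, see \eqref{op}.

\subsection{Proofs of the local laws and of exact separation}\label{sec:concl}

\begin{proof}[Proof of Theorem~\ref{thm:2G}]
With very high probability $(1,H)\in\cU$. Row 5 then bounds the relative error by $\psi^3\ell^{-1/2}\log N$, and $\xi$ can be taken arbitrarily small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1G}]
Use the triple $(z,z,B)$ and drop the index $i$. The event $\Xi_z$ contains $\{(1,H)\in\cU\}$, so it has very high probability.

By Proposition~\ref{prop:main} we may add $Z_B/\psi$ to the family. Let $S$ be formed from the enlarged family with a large fixed exponent $p'$. Let $0\le\phi\le1$ be smooth, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty]$. We apply \eqref{cum} to $\Phi=|Z_B|^{2p}\phi(S)$. The terms in which a derivative hits $\phi(S)$ are $O(\psi^{2p}r)$ and vanish unless $S\ge\frac12$. By Lemma~\ref{lem:stab} their expectation is $O(N^{-1})$ if $p'$ is large. The last term of \eqref{cum} is $O(N^2\psi^{10p-K/8})$, which is $O(N^{-1})$ if $K$ is large. Hence \eqref{leib} gives
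\[
\frac{\dd}{\dd t}\E\Phi\lesssim r\sqrt\vartheta\,(\E\Phi+1)+N^{-1}.
\]
Since $\int_0^1r\sqrt\vartheta\,\dd t=\sqrt{1-q}\int_0^1(1-tq)^{-3/2}\dd t\le2$, Gronwall's lemma yields $\E\Phi(1,H)\lesssim1$.

It remains to replace $\phi(S)$ by the indicator of $\Xi_z$. At $t=1$, with $V=W+\av M$,
\[
G-M=M(VGV-V)M,\qquad MBM=D-\av DM^2 .
\]
As $\|D\|_2\le N\sigma$ and $\|M\|^2\lesssim N$, we get $|Z_B|\lesssim N^3(1+\|W\|)^2$ on $\Xi_z$. By Cauchy--Schwarz, the event $\Xi_z\cap\{S\ge\frac12\}$ contributes $O(N^{-1})$ if $p'$ is large. This proves \eqref{1G}. The bound \eqref{iso} is the case $B=N\bm y\bm x^*$, by \eqref{sigmacomp} and Lemma~\ref{lem:M}(iv).

For GUE and $p=1$ there is no error in \eqref{cum}. On $\{S\le1\}$, row 5 gives
\[
\cL|Z_B|^2=\frac{\|X\|_2^2}{N^2\sigma^2}+2\Re(\bar Z_B\cL Z_B)=\frac{\|x\|_2^2}{N^2\sigma^2}+O\big(\psi^5\ell^{-1/2}\vartheta r\big),
\]
where we used $N^2\sigma^2\sim\beta(1)$. Finally $\int_0^1\vartheta r\,\dd t=1$, and $\int_0^1\|x\|_2^2\,\dd t=N^2\sigma^2$ by \eqref{freegram}.
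\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rig}(a)]
Take $z_1=z_2=E$, so that $z(t)$ is real. With very high probability $\|W\|\le N$, and $\|(H_t-z(t))^{-1}\|\le N$ for all $t\in N^{-10}\mathbb Z\cap[0,1]$. Between consecutive such times, $H_t-z(t)$ changes by $O(N^{-4})$. It is therefore invertible for all $t$, and $\mathcal N(E)$ equals the number of eigenvalues of $H_0$ below $\omega$.

By Lemma~\ref{lem:free}, $h_t-z(t)$ is also invertible for all $t$. Its negative spectral projection is thus norm continuous in $t$, and so has constant trace. Hence $\mathcal N_\mu(E)$ equals the same number.
\end{proof}

\section{The closed system: Proof of Proposition \ref{prop:main}}\label{sec:prop}

All estimates in this section are on $\cU$. We treat each of the three triples with its own $r$, which is at most that of the given triple. Rows 1--3 are treated within the auxiliary triples.

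\subsection{A priori bounds}
The matrices $G_i$ and $M_i$ are normal. Rows 2, 3 and 5, together with \eqref{Mnorm}, give
\begin{equation}\label{entries}
\|G_i\|_2^2\le\frac2{\beta_i},\qquad\|G_i\bm e_a\|^2=\|G_i^*\bm e_a\|^2\le\frac{2m_a^2}{\beta_i}\lesssim\frac{N\vartheta_i}\ell,\qquad|(G_i)_{ab}|\lesssim m_a\wedge m_b .
\end{equation}
Since $\vartheta_i\lesssim\vartheta_0$, \emph{all} inner products of $G_1,G_2,X$ differ from the free ones by $O(\psi^3\ell^{-1/2}\vartheta_0n_Yn_{Y'})$. Lemma~\ref{lem:energy} and \eqref{elem} thus give
\begin{equation}\label{XHS}
\|X\|_2\lesssim n_X,\qquad\|X+c(G_1-G_2)\|_2^2\le\vartheta_1\vartheta_2+O(\psi^3\ell^{-1/2}\vartheta_0n_X^2)\le2\vartheta_1\vartheta_2 .
\end{equation}
Next we claim the operator norm bounds
\begin{equation}\label{op}
\|G_i\|^2\lesssim\frac{N\vartheta_i}{\ell\beta_i}\lesssim\frac{N^2}\ell,\qquad\|X\|^2\lesssim N\vartheta_0n_X^2 .
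\end{equation}
If $\ell_0(z_i)\ge\ell(z_i)/2$, the first follows from $|\Im z_i(t)|=\beta_i|\Im\omega_i|$ and \eqref{basic}. Otherwise Lemma~\ref{lem:M}(iii) applies. In the auxiliary triple,
\[
X=\frac{1-t\av{M_i^2}}{1-\av{M_i^2}}\,\frac{G_i^2}{\|g(z_i)^2\|_2},\qquad\Big|\frac{1-t\av{M_i^2}}{1-\av{M_i^2}}\Big|\ge\frac1{2\vartheta_i},
\]
and $\|X\|_2\le\sqrt2\,\vartheta_i$ by \eqref{XHS}. Hence
\[
\|G_i\|^2\le\sqrt N\|G_i^2\|_2\lesssim\sqrt N\vartheta_i^2\|g(z_i)^2\|_2\lesssim\frac{N\vartheta_i^2}{\ell\beta_i(1)}=\frac{N\vartheta_i}{\ell\beta_i}.
\]
The second bound in \eqref{op} now follows from $\|X\|\le\sqrt N\|X+c(G_1-G_2)\|_2+|c|(\|G_1\|+\|G_2\|)$.

\subsection{The drift}
In every row $0\le\partial_t\log w\lesssim r$. To verify \eqref{drift} it therefore suffices to show
\begin{equation}\label{drift2}
\cL\Delta=\mathsf b\Delta+O(\psi^{j-1}rw),\qquad|\mathsf b|\le\partial_t\log w+O(r/\psi).
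\end{equation}
We have $\partial_{ab}G_i=-G_iE^{ab}G_i$ and $\partial_{ab}X=-G_1E^{ab}X-XE^{ab}G_2$. Since $\frac1N\sum_{a,b}E^{ab}RE^{ba}=\av R$, the choice of $z_i(t)$ and $A(t)$ gives
\begin{equation}\label{LG}
\cL G_i=\delta_iG_i^2,\qquad\cL X=\delta_1G_1X+\delta_2XG_2+\delta_XG_1G_2 .
\end{equation}
By rows 1 and 4 and \eqref{entries}--\eqref{op},
\begin{equation}\label{LY}
|\delta_i|\,\|G_i\|\lesssim\psi\ell^{-1}\vartheta_0r,\qquad\|\cL Y\|_2\lesssim\psi^2\ell^{-1}\vartheta_0r\,n_Y\quad\text{for }Y\in\{G_1,G_2,X\}.
\end{equation}

\emph{Row 5.} The product rule reads
\[
\cL(Y,Y')=(\cL Y,Y')+(Y,\cL Y')+\frac1N\sum_{a,b}(\partial_{ab}Y,\partial_{ab}Y').
\]
The first two terms are $O(rw)$ by \eqref{LY}. Because $\frac1N\sum_{a,b}(UE^{ab}V,U'E^{ab}V')=(U,U')(V,V')$, the last term is the right side of \eqref{ODE} with $G_1,G_2,X$ in place of $g_1,g_2,x$. We subtract \eqref{ODE} and consider the three cases.
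\begin{itemize}
\item For $(G_1,G_2)$ we get $\mathsf b=2(g_1,g_2)$, so $|\mathsf b|\le2\kappa_0\le\kappa_0+\frac12(\kappa_1+\kappa_2)=\partial_t\log w$. The remaining term is $\Delta^2=O(rw)$.
\item For $(G_i,X)$ we get $|\mathsf b|\le\kappa_i+\kappa_0\le\kappa_0+\frac12(\kappa_i+\kappa_*)=\partial_t\log w$. The remaining term is $(G_i,X)$ times the errors of $(G_i,G_i)$ and $(G_i,G_{i'})$, which is $O(\psi rw)$.
\item For $(X,X)$ we get $\mathsf b=\kappa_1+\kappa_2\le\kappa_0+\kappa_*=\partial_t\log w$. The remaining terms contain only errors of the previous two kinds, and they are $O(\psi^2rw)$.
\end{itemize}

\emph{Rows 1 and 4.} By \eqref{LG},
\[
\cL\delta_i=\av{G_i^2}\delta_i,\qquad\cL\delta_X=\av{G_1G_2}\delta_X+\delta_1\av{G_1X}+\delta_2\av{XG_2}.
\]
We have $\|G_i\|_2^2=\kappa_i+O(\psi\ell^{-1/2}r)$. Up to $O(r/\psi)$, the two coefficients are therefore bounded in modulus by $\kappa_i$ and by $\frac12(\kappa_1+\kappa_2)\le\frac12(\kappa_0+\kappa_*)$. The respective values of $\partial_t\log w$ are $\kappa_i$ and $\frac12(\kappa_0+\kappa_*)$. The last two terms are $O(|\delta_i|n_{G_i}n_X)=O(\psi rw)$.

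\emph{Rows 2 and 3.} By \eqref{entries}, $|\cL(G_i)_{ab}|\le2|\delta_i|m_am_b/\beta_i\lesssim rw$, so $\mathsf b=0$ in row 2. In row 3,
\[
\cL\|G_i\bm e_a\|^2=\big(\|G_i\|_2^2+O(|\delta_i|\|G_i\|)\big)\|G_i\bm e_a\|^2 ,
\]
so $\cL\Delta=\kappa_i\Delta+O(\psi rw)$.

\emph{Row 6.} Drop the index $i$. By \eqref{XHS}, the rows and columns of $X$ have length $O(\sqrt N\vartheta)$. Hence \eqref{entries} gives
\[
|\cL X_{ab}|\lesssim|\delta|\sqrt{N\vartheta/\ell}\,\sqrt N\vartheta+|\delta_X|N\vartheta/\ell\lesssim\psi^3\ell^{-1/2}rw\le rw .
\]
This proves \eqref{drift2} in all rows.

Finally, if $z_1=z_2$, then $\cL\av{(G-M)A(t)}=\delta\av X-\av D\delta=\delta\,\delta_X$. Since $\sigma\sim\sqrt{\beta(1)}/N$ by \eqref{sigmacomp}, rows 1 and 4 give the stated bound on $\cL Z_A$.

\subsection{The weights}
It remains to show that each $\Delta$ has weight $w$. For a matrix $R$ let
\[
|R|_\infty=\max_{a,b}|R_{ab}|,\qquad|R|_{\rm d}^2=\sum_a|R_{aa}|^2,\qquad|R|_{\rm F}^2=\sum_{a,b}|R_{ab}|^2 .
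\]
We say that $R$ has \emph{size} $v$ and \emph{type} $\tau\in\{-1,0,1\}$ if
\[
|R|_\infty\lesssim v,\qquad|R|_{\rm d}^2\lesssim v^2r^{\tau_+},\qquad|R|_{\rm F}^2\lesssim v^2r^{1+\tau}.
\]

\begin{lemma}[Summation]\label{lem:sum}
Let $R_1,\dots,R_k$ have types that sum to zero and sizes with product $v$. Let $T_{ab}=\Tr(E_1R_1\cdots E_kR_k)$, where each $E_l$ is $E^{ab}$ or $E^{ba}$ according to a fixed pattern. Then $|T_{ab}|\lesssim v$ and $\sum_{a,b}|T_{ab}|^2\lesssim rv^2$. If $k\ge3$, or if $k=2$ and $E_1=E_2=E^{ab}$, then also $\sum_{a,b}|T_{ab}|\lesssim rv$.

The same holds if all types are $0$ and the bound on $|R_l|_{\rm d}$ is dropped for one $l$.
\end{lemma}

\begin{proof}
Let $a\ne b$. Then $T_{ab}$ is a product of one entry of each $R_l$. Both $a$ and $b$ occur $k$ times as an index, so there are as many $aa$-entries as $bb$-entries. Divide the factors into groups, each being either one off-diagonal entry or a pair of an $aa$-entry and a $bb$-entry.

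Normalize all sizes to one. The squared $\ell^2$ norm of a group, as a function of $(a,b)$, is $O(r^e)$. Here $e=1+\tau$ for a single entry and $e=\tau_++\tau'_+$ for a pair, so $e\in\{0,1,2\}$. Suppose that no group has $e=0$. Then no pair consists of two factors of type $-1$, so in each group $e$ is at most one plus the sum of its types. As all types sum to zero, every group then has $e=1$.

In either case some group has $e\le1$, and if there are at least two groups, some two have exponents with sum at most $2$. There are at least two groups in the situations where the $\ell^1$ bound is claimed. We bound the chosen groups in $\ell^2$ and the others in $\ell^\infty$.

For $a=b$, treat each factor as a group and use $|R_l|_{\rm d}^2\lesssim r$. In the last variant $|R_l|_{\rm d}^2\le|R_l|_{\rm F}^2\lesssim r$, so every group has $e\le1$.
\end{proof}

Let $\sG$ denote any of the matrices $N^{-1/2}G_i$, $N^{-1/2}G_i^*$, and put $u=\sqrt{\vartheta_0/\ell}\le\psi^{-1}$. By \eqref{entries}, \eqref{op} and $\sum_am_a^2\le N$, the rows and columns of $\sG$ have length $O(u)$, and
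\[
|\sG|_{\rm d}\lesssim1,\qquad|\sG|_{\rm F}\lesssim\sqrt r,\qquad\|\sG\|\lesssim u\sqrt r .
\]
For any matrix $V$ this implies $|\sG V|_\infty+|\sG V|_{\rm d}\lesssim u|V|_{\rm F}$ and $|\sG V|_{\rm F}\lesssim u\sqrt r|V|_{\rm F}$, the same for $V\sG$, and $|\sG V\sG|_\infty\lesssim u^2\|V\|$. We obtain the following types and sizes:
\begin{equation}\label{types}
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|ccccc}
&V&\sG V,\ V\sG&\sG V\sG&\sG&\sG\sG\\\hline
\text{type}&-1&0&1&0&1\\
\text{size}&|V|_{\rm F}&u|V|_{\rm F}&u^2|V|_{\rm F}&1&u
\end{array}
\end{equation}

Let $\sY$ denote any of the matrices $Y/(\sqrt Nn_Y)$, $Y\in\{G_1,G_2,X\}$, or their adjoints. Then $|\sY|_{\rm F}\lesssim1$, and \eqref{op} gives $\|\sY\|\lesssim\sqrt{\vartheta_0}$. Hence $|\sY\sY|_{\rm F}\lesssim\sqrt{\vartheta_0}$.

A $k$-th derivative of $\sY$, multiplied by $N^{-k/2}$, is a signed sum of boundedly many words. Each word has one letter $\sY$ and $k$ letters $\sG$, with a matrix unit between any two consecutive letters. The $k$-th derivatives of the traces below are therefore sums of terms $T_{ab}$ as in Lemma~\ref{lem:sum}. In each case we list the blocks $R_l$ that are not a single $\sG$, up to reversing the order of letters in a block. There are at most four of them. Each other block has entries $O(u)=O(\psi^{-1})$, which gives the factor $\psi^{-(k-4)_+}$ in \eqref{weight}. The other bounds in \eqref{weight} follow from Lemma~\ref{lem:sum} once types and sizes are checked.

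\emph{Rows 1 and 4.} For $\Tr\sY$ the possible lists are $\{\sG\sY\}$ and $\{\sG\sG,\sY\}$. By \eqref{types}, $\Tr\sY$ has weight $u$. Thus $\av Y$ has weight $un_Y/\sqrt N=w$.

\emph{Row 5.} Consider $\Tr(\sY\sY)$. If only one of the two factors is differentiated, the list is
\[
\{\sG\sY\sY\}\quad\text{or}\quad\{\sG\sY\sG,\ \sY\}.
\]
If both are differentiated, exactly two blocks have two letters, and the list is one of
\[
\{\sG\sY,\ \sG\sY\},\quad\{\sG\sG,\ \sY\sY\},\quad\{\sG\sG,\ \sG\sY,\ \sY\},\quad\{\sG\sG,\ \sG\sG,\ \sY,\ \sY\}.
\]
In all six cases the types sum to zero, and the product of the sizes is $O(u\sqrt{\vartheta_0}+u^2)=O(\vartheta_0/\sqrt\ell)$. So $(Y,Y')$ has weight $\vartheta_0n_Yn_{Y'}/\sqrt\ell$.

In the remaining cases $z_1=z_2$, and we drop the index $i$.

\emph{Row 3.} Repeat the argument for row 5 with $\sY=\sqrt\beta\,m_a^{-1}G\bm e_a\bm e_a^*$ and its adjoint. Now we use only $|\sY|_{\rm F}+|\sY\sY|_{\rm F}\lesssim1$. This shows that $\beta m_a^{-2}\|G\bm e_a\|^2$ has weight $u\le\ell^{-1/2}$.

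\emph{Row 6.} Let $\sY=X/(\sqrt N\vartheta)$, so that $|\sY|_{\rm F}\lesssim1$ by \eqref{XHS}. An entry of $\sY$ equals $\Tr(\sY F)$ for a fixed matrix unit $F$, and the lists are $\{\sG F\sY\}$ and $\{\sG F\sG,\sY\}$. Put $v=\sqrt{\beta/\ell}$. By \eqref{entries} and \eqref{Mnorm}, the entries of $\sG$ are $O(v)$, and its rows and columns have length $O(v\sqrt r)$. So the rank one matrix $\sG F\sY$ has type $0$ and size $v$, while $\sG F\sG$ has type $1$ and size $v^2$. The entries of $X$ thus have weight $v\sqrt N\vartheta=w$.

\emph{Row 2 and $Z_A$.} For $\Tr(GB)$ the only block other than $\sG$ is $N^{-1/2}GBG$. By the last part of Lemma~\ref{lem:sum}, $\Tr(GB)$ has weight $v/\sqrt N$ whenever
\[
|GBG|_\infty\lesssim v,\qquad|GBG|_{\rm F}\lesssim v\sqrt r .
\]
For $B=\bm e_b\bm e_a^*$, \eqref{entries} allows $v=m_am_b/\sqrt\beta$, which settles row 2. For $B=A(t)$ we have $GBG=X$ and may take $v=\sqrt{N\beta}\,\vartheta$. Indeed, $|X|_{\rm F}\lesssim\sqrt N\vartheta$ by \eqref{XHS}, $|X-D|_\infty\le v$ by row 6, and $|D|_\infty\le\sqrt N\|D\|_2\le\sqrt N\beta(1)\le v$ by \eqref{freegram}. Hence $\av{GA(t)}$ has weight $\sqrt\beta\,\vartheta/N\sim\sigma\sqrt\vartheta$. This completes the proof of Proposition~\ref{prop:main}. \qed

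\appendix
\section{Proofs of the deterministic lemmas}\label{app}

\subsection{Proof of Lemmas \ref{lem:free} and \ref{lem:formula}}
We use the Fock space realization of $s$ \cite{Voi,Shl}. Let $\mathcal F=\bigoplus_{n\ge1}(\C^{N\times N})^{\otimes n}$, where each factor carries the inner product $(\cdot,\cdot)$. Let $\Omega$ be the identity matrix in the summand $n=1$. Matrices act by left multiplication on the first factor, and $\cc v:=\bm1\otimes v$. For every matrix $B$,
\[
\cc^*B\cc=\av B,\qquad\cc^*B\Omega=0 .
\]
The element $s=\cc+\cc^*$ is standard semicircular and free from $\C^{N\times N}$, and the trace is the vector state of $\Omega$.

Put $\cc_t=\sqrt t\,\cc$. Multiplying out gives a factorization of the kind used in \cite{Lehner},
\[
h_t-z_i(t)=(1+\cc_t^*M_i)\,M_i^{-1}\,(1+M_i\cc_t).
\]
Since $\|M_i\cc\|^2=\|\cc^*M_i\|^2=q_i<1$, all three factors are invertible, and
\[
g_i\Omega=(1+M_i\cc_t)^{-1}M_i\Omega=M_i(1+\cc_tM_i)^{-1}\Omega .
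\]
Let $v=(1+\cc_tM_2)^{-1}\Omega=\Omega-\cc_tg_2\Omega$. Then
\[
(h_t-z_1(t))(1+M_1\cc_t)^{-1}Dv=A_0g_2\Omega+\cc_t^*Dv=A(t)g_2\Omega ,
\]
so $x\Omega=(1+M_1\cc_t)^{-1}Dv$. These formulas are equivalent to the recursions
\[
g_i\Omega=M_i-\sqrt t\,M_i\otimes g_i\Omega,\qquad x\Omega=D-\sqrt t\,M_1\otimes x\Omega-\sqrt t\,D\otimes g_2\Omega .
\]
The component $n=1$ of $g_i\Omega$ is the conditional expectation, and it equals $M_i$. Taking inner products gives
\begin{align*}
(g_i,g_j)&=\zeta_{ij}\big(1+t(g_i,g_j)\big),\qquad(g_i,x)=(M_i,D)\big(1+t(g_i,g_2)\big)+t\zeta_{i1}(g_i,x),\\
\|x\|_2^2&=\|D\|_2^2\big(1+t\|g_2\|_2^2\big)+tq_1\|x\|_2^2+2t\Re\big[(M_1,D)(x,g_2)\big].
\end{align*}
Solving these equations in order yields \eqref{freegram}.

For $z\notin\R$, the point $\omega=z+\av{M(z)}$ satisfies $\Im z=(1-\|M\|_2^2)\Im\omega$. Hence $\|M\|_2^2<1$; this is Biane's description of the subordination domain \cite{Biane}. Lemma~\ref{lem:formula} is now the case $t=1$ of \eqref{freegram}. Being the conditional expectation of $g(z)$, $M(z)$ extends continuously to real $z\notin\supp\mu$. The identities $(H_0-\omega)M=1$ and $\beta=(1+\|g\|_2^2)^{-1}$ persist there, so Lemma~\ref{lem:free} applies to such $z$ as well. \qed

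\subsection{Proof of Lemma \ref{lem:M}}
(i) We have $\ell_0/\eta=N\nu$, and $\partial_\eta\nu=\Re\omega'(z)=\Re(1/b)>0$ because $|\av{M^2}|<1$. The function $\ell_0/\eta^2=N(1+\|g\|_2^2)$ decreases. Finally $\eta\le\nu\le\eta+1$.

(ii) Use $\|M\|\le1/\nu$ and $\|g^2\|_2^2\le\|g\|_2^2/\eta^2\le1/(\beta\eta^2)$.

(iii) The bound on $\|g^2\|_2$ follows from the definition of $\ell$. We have $b-\beta=-2\ii\Im\omega\,(M,M^2)$, so \eqref{basic} gives
\[
|b-\beta|^2\le2\nu^2\beta Q\le8|b|^2\ell_0/\ell^2\le|b|^2/4 .
\]
Thus $|b|\le2\beta$, and $\|M\|^4\le NQ\le16N^2\beta^2/\ell^2$.

(iv) By (ii) and (iii), $\|M\|^2\lesssim N\beta$ and $\s(z,z;\bm1)=\beta\|g^2\|_2\lesssim\sqrt N$. Normalize $\|M\bm x\|=\|M\bm y\|=1$ and put $a=\av{M\bm y\bm x^*M}$, so that $|a|\le1/N$. The matrix $\bm y\bm x^*-a$ has $D=M\bm y\bm x^*M$. By \eqref{sformula},
\[
\s(z,z;\bm y\bm x^*-a)^2\le\frac1N+\frac{2\|M\|^2}{N^2\beta}\lesssim\frac1N .
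\]
The claim follows because $\s(z,z;\cdot)$ is a norm. \qed

\subsection{Proof of Lemma \ref{lem:gap}}
Let $\alpha=N\eta^4\|g^2\|_2^2$. Then $\ell=\ell_0(1+\alpha^{-1/2})\ge2\ell_0$, so $|b|\le2\beta$ by Lemma~\ref{lem:M}(iii). By \eqref{basic}, $N\nu^4Q\le4\alpha$. Consequently
\[
\nu^4\|M\|^4\le4\alpha,\qquad\nu^2Q\le4\alpha\beta/\ell_0\le\alpha\beta .
\]
For small $\alpha$ the matrix $M'=(H_0-\Re\omega)^{-1}$ therefore exists. In the eigenbasis of $H_0$,
\[
M'=M\big(1+O(\nu|M|)\big),\qquad M'^2=|M|^2\big(1+O(\nu^2|M|^2)\big).
\]
It follows that $\beta':=1-\|M'\|_2^2=\beta+O(\nu^2Q)\sim\beta$, and
\[
|\av{M'^3}|+|\av{M'|M|^2}|\lesssim|(M,M^2)|+\nu Q\lesssim\sqrt{\beta Q}.
\]
By Lemma~\ref{lem:free}, the real point $z'=\Re\omega-\av{M'}$ lies outside $\supp\mu$, and $M(z')=M'$. Moreover
\[
|\Re z-z'|=\nu^2|\av{M'|M|^2}|\lesssim\sqrt\alpha\,\beta\nu=\sqrt\alpha\,\eta .
\]
At $z'$ we have $b'=\beta'$ and $Q'\lesssim Q$. Hence \eqref{basic} gives $\|g(z')^2\|_2^2=Q'/\beta'^4\lesssim\|g(z)^2\|_2^2$, and so $\ell(z')\gtrsim\alpha^{-1/2}\ell_0(z)$. It remains to take $\alpha_0$ small. \qed

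\subsection{Proof of Lemma \ref{lem:low}}
We use a M\"obius transformation of the creation operators, as in \cite{Voi}. Let $R=(1+M\cc)^{-1}$ and $v_0=R\Omega$, so that $\|v_0\|^2=1/\beta$. For a matrix $U$ put
\[
T_U=RU\cc,\qquad\widehat T_U=T_U+(M,U)/\beta,\qquad[U]^2=\|U\|_2^2+|(M,U)|^2/\beta .
\]
From $\beta R^*R=R+R^*-1$ and $R=1-M\cc R$ we get
\[
\beta\,T_U^*T_V=(U,V)-(U,M)T_V-(M,V)T_U^*,\qquad\beta\,T_U^*v_0=-(U,M)v_0 .
\]
Hence $\widehat T_U^*\widehat T_V$ is a scalar, equal to $[U]^2/\beta$ if $U=V$, and $\widehat T_U^*v_0=0$. The vectors $\widehat T_{U_1}\cdots\widehat T_{U_n}v_0$ are therefore orthogonal for different $n$, and their squared norms are $\beta^{-n-1}\prod_l[U_l]^2$.

By the formula for $x\Omega$ above,
\[
\big(g(z_1)Ag(z_2)\Omega\big)\otimes\bm1=R(z_1)\,D(z_1,z_2;A)\,\cc\,R(z_2)\Omega .
\]
Apply $\partial_{z_1}\partial_{z_2}$ at $z_1=z_2=z$, using $\partial_zR=-b^{-1}T_{M^2}R$. This shows that $(g^2Ag^2\Omega)\otimes\bm1$ equals $b^{-2}\widehat T_{M^2}\widehat T_D\widehat T_{M^2}v_0$ plus a combination of such vectors with $n\le2$. Thus
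\[
\|g^2Ag^2\|_2^2\ge|b|^{-4}\beta^{-4}[M^2]^4[D]^2 .
\]
Finally, $2[M^2]^2\ge Q=|b|^2\beta^2\|g^2\|_2^2$ by \eqref{basic}, and $2[D]^2\ge\beta^2\|gAg\|_2^2$ by \eqref{sformula}. \qed

\end{document}
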